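\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal E}
\newcommand{\loc}{\textup{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[ACF Almost Monotonicity in Homogenization]{ACF Almost Monotonicity in Homogenization with Applications to Two-Phase Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove large-scale Alt--Caffarelli--Friedman and Caffarelli--Jerison--Kenig estimates for divergence form operators with bounded measurable symmetric coefficients. The only assumption is that the correctors are sublinear at a square Dini rate, which holds in all periodic media and in random media with finite range of dependence. The exponent two is optimal, and we construct a stationary ergodic medium in which the estimates fail. As an application, we obtain a Lipschitz bound, uniform in the period, for solutions of two-phase problems that need not minimize any energy.
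\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the theory of two-phase free boundary problems rests on the fact that two non-negative subharmonic functions with disjoint supports cannot both grow sublinearly. Its quantitative form is the Alt--Caffarelli--Friedman (ACF) monotonicity formula \cite{ACF}. The formula was extended to bounded right-hand sides in \cite{CJK}, and to variable coefficients in \cite{C,MP,AGMT}. For variable coefficients one freezes the matrix at the base point, and so the constants depend on its modulus of continuity. For a periodic matrix they degenerate as the period tends to zero.

For a single solution this difficulty is resolved by the large-scale regularity theory of homogenization \cite{AL,AS,GNO}. For two phases, to our knowledge, no ACF bound independent of the period was known, even for smooth coefficients. Abedin and Feldman \cite{AF} point out that it is unclear how to use such formulae in periodic media. They prove a large-scale Lipschitz estimate by another method, and stress that their results hold only for energy minimizers.

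The aim of this paper is to decide whether the ACF formula survives homogenization. Our starting point is an idea of Eberle, Salib, Weiss and Shahgholian \cite{ESWS}. They obtain almost monotonicity at infinity for compactly perturbed solutions of the obstacle problem by borrowing it, through a replacement and a stability estimate, from the unperturbed problem seen under blow-down. An oscillating medium also disappears under blow-down, although only weakly, and we will borrow monotonicity from the homogenized operator.

Throughout, $n\ge2$ and $L=\dv(A\nabla\,\cdot\,)$, where $A$ is symmetric and measurable on $\R^n$ with $\Lambda^{-1}I\le A\le\Lambda I$. We suppose that there are \emph{correctors} $\phi_i\in H^1_\loc$ and skew-symmetric matrix fields $\sigma_i\in L^\infty_\loc$ with
\begin{equation}\label{eq:corr}
A(e_i+\nabla\phi_i)=e_i+\dv\sigma_i,\qquad i=1,\dots,n.
\end{equation}
Here the homogenized matrix has been normalized to $I$ by a linear change of variables. The distance from $L$ to the Laplacian above scale $r$ is measured by the non-increasing function
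\[
\omega(r)=\min\Big\{1,\ \sup_{s\ge r}\frac1s\osc_{B_s}(\phi,\sigma)\Big\}.
\]

\subsection{Results}
Given a constant $F\ge0$, we call $u_1,u_2\in H^1_\loc(B_R)$ an \emph{$F$-admissible pair} if
\[
u_i\ge0,\qquad Lu_i\ge-F,\qquad u_1u_2=0\qquad\text{in }B_R,
\]
and an \emph{admissible pair} if $F=0$. Let $\rho=c_n(1-|x|^2)_+$, with $\int\rho=1$. Alongside the ACF functional $\Phi$ we use a functional $\Psi$ that contains no derivatives:
\[
\Phi(r)=\frac1{r^4}\prod_{i=1}^2\int_{B_r}\frac{|\nabla u_i|^2}{|x|^{n-2}},\qquad
\Psi(r)=\frac{H_1(r)H_2(r)}{r^4},\qquad H_i(r)=\int u_i(rx)^2\rho(x)\,dx .
\]

\begin{thm}\label{thm:acf}
Set $\mathcal D(r,R)=\int_r^R\omega(s)^2\frac{ds}{s}$. There is $C=C(n,\Lambda)$ such that every admissible pair in $B_R$ satisfies, for $0<r<R$,
\begin{align}
\Psi(r)&\le \exp\big(C\omega(r)^{1/5}+C\mathcal D(r,R)\big)\,\Psi(R),\label{eq:Psi}\\
\Phi(r)&\le Ce^{C\mathcal D(r,R)}\,\Phi(R).\label{eq:Phi}
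\end{align}
Every $F$-admissible pair in $B_R$ satisfies, for $0<r\le R/8$,
\begin{equation}\label{eq:CJK}
\Phi(r)\le Ce^{C\mathcal D(r,R)}\Big(F^2R^2+\frac1{R^2}\fint_{B_R}(u_1^2+u_2^2)\Big)^2 .
\end{equation}
\end{thm}

In particular, $\Psi$ is exactly monotone for the Laplacian. If $\mathcal D(1,\infty)<\infty$, we also get a Liouville theorem: an admissible pair in $\R^n$ with $\liminf_{R\to\infty}\Psi(R)=0$ has a component that vanishes identically.

\begin{cor}\label{cor:media}
\textup{(a)} Let $A$ be periodic. Then $\mathcal D(1,\infty)\le C$, and admissible pairs satisfy
\[
\Psi(r)\le(1+Cr^{-1/5})\Psi(R),\qquad \Phi(r)\le C\Phi(R)\qquad\text{for }1\le r<R,
\]
where $C$ depends only on $n$, $\Lambda$ and the period lattice.

\textup{(b)} Let $A$ be a stationary random field with finite range of dependence, or more generally one satisfying \eqref{eq:moment}. Then almost surely the same holds, with another positive exponent in place of $1/5$, for $r$ larger than a finite random radius.
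\end{cor}

The large-scale Lipschitz estimate for a single solution holds in every stationary ergodic medium, with no rate \cite{GNO}. The two-phase estimate does not.

\begin{thm}\label{thm:sharp}
Let $n=2$.

\textup{(a)} For every small $\eps>0$ there are a matrix $A$ with $\Lambda=2$ and $\omega\le C\eps$, and an admissible pair in $\R^2$, such that $\Phi(r)/\Phi(R)=\Psi(r)/\Psi(R)\ge(R/r)^{c\eps^2}$ for all $r<R$. Hence $\omega^2$ cannot be replaced by a higher power of $\omega$ in Theorem \ref{thm:acf}.

\textup{(b)} There is a stationary ergodic field $A=\diag(1,a(x_1))$, with $\frac12\le a\le\frac32$, for which the following holds almost surely. We have $\omega(r)\to0$ as $r\to\infty$, and yet $\sup\Phi(r)/\Phi(R)=\infty$ for every large $r$. The supremum is over $R>r$ and admissible pairs in $B_R$.
\end{thm}

For the application, fix a non-decreasing $G:[0,\infty)\to[0,\infty)$ and put $G(\infty)=\infty$. We say that a continuous $u\in H^1_\loc(B_R)$ \emph{solves the two-phase problem} if $Lu=0$ in $\{u\ne0\}$ and, whenever a ball contained in $\{\pm u>0\}$ touches $\{u=0\}$ at $y$ with inner normal $\nu$,
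\begin{equation}\label{eq:fb}
\liminf_{s\downarrow0}\frac{u_\pm(y+s\nu)}s\le G\Big(\limsup_{s\downarrow0}\frac1s\sup_{B_s(y)}u_\mp\Big).
\end{equation}
This is a weak form of $|\nabla u_\pm|\le G(|\nabla u_\mp|)$. That inequality follows, with $G(s)=C(1+s)$, from the Bernoulli condition $A\nabla u_+\cdot\nabla u_+-A\nabla u_-\cdot\nabla u_-=Q(x)$ with $Q$ bounded.

\begin{thm}\label{thm:lip}
Let $A$ be periodic and H\"older continuous. Suppose that $u$ solves the two-phase problem in $B_R$, where $R\ge4$, and that $|u|\le KR$. Then
\[
\|\nabla u\|_{L^\infty(B_{R/2})}\le C\big(1+K+G(CK^2)\big),
\]
where $C$ depends only on $n$, $\Lambda$, the period lattice and the H\"older exponent and norm of $A$.
\end{thm}

After rescaling, this is an estimate for $\dv(A(x/\eps)\nabla\,\cdot\,)$ that is uniform in $\eps$. Compared with \cite{AF}, we assume H\"older coefficients but no minimality, and the bound holds at all scales.

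In \cite{ESWS} the perturbation has compact support, so a single replacement on the largest ball is enough. Here it is present at every scale, and the losses must be summed. Moreover, the Dirichlet energies in $\Phi$ need not converge under homogenization, which is why we work with $\Psi$. We first prove a stable form of the inequality behind the monotonicity of $\Psi$ for the Laplacian (Proposition \ref{prop:FH}). We then transfer it to $L$, at each scale, by a polynomial replacement (Lemma \ref{lem:replace}). The loss has size $\omega$, but its leading part is a total derivative. What remains is $\omega$ times the distance to a linear function, and stability absorbs this at the cost of $\omega^2$.

\subsection{Structure of the Paper}
Section \ref{sec:prelim} contains estimates for subsolutions and correctors, and the constant coefficient inequality. Theorem \ref{thm:acf} is proved in Section \ref{sec:acf}, Theorem \ref{thm:sharp} in Section \ref{sec:sharp}, and Theorem \ref{thm:lip} in Section \ref{sec:lip}. In the appendix we bound $\omega$ in periodic and random media and deduce Corollary \ref{cor:media}.

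\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We write $f_\pm=\max\{\pm f,0\}$ and sum over repeated indices. In Sections \ref{sec:prelim}--\ref{sec:sharp}, the constants $c,C$ are universal, meaning that they depend only on $n$ and $\Lambda$. Let $\kappa=\frac{c_n}4(1-|x|^2)_+^2$, so that $\kappa\in C^{1,1}(\R^n)$ and $\nabla\kappa=-x\rho$. Such weights are familiar from frequency function arguments \cite{K}. We set
\[
\langle f,g\rangle=\int fg\rho,\qquad \|f\|^2=\langle f,f\rangle,\qquad \E(f,g)=\int\kappa\nabla f\cdot\nabla g,\qquad \E_A(f)=\int\kappa A\nabla f\cdot\nabla f,
\]
and $\E(f)=\E(f,f)$.

\subsection{Admissible pairs}
Since $\rho$ is radially decreasing, $r^nH_i(r)$ is non-decreasing. Thus
\begin{equation}\label{eq:trivial}
r^{2n+4}\Psi(r)\ \text{ is non-decreasing.}
\end{equation}
The local maximum principle \cite[Theorem 8.17]{GT} gives
\begin{equation}\label{eq:sup}
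\sup_{B_r}u_i^2\le C\big(H_i(2r)+F^2r^4\big).
\end{equation}
Testing the equation with $u_i\eta$, for $\eta\ge0$ bounded, in $H^1$ and of compact support, we get
\begin{equation}\label{eq:square}
-\int A\nabla(u_i^2)\cdot\nabla\eta\ge2\int\eta A\nabla u_i\cdot\nabla u_i-2F\int\eta u_i .
\end{equation}

\begin{lem}\label{lem:compare}
For an $F$-admissible pair in $B_{4r}$ we have
\[
\int_{B_r}|\nabla u_i|^2|x|^{2-n}\le C\big(H_i(4r)+F^2r^4\big).
\]
Admissible pairs satisfy $\Phi(r)\le C\Psi(4r)$ and $\Psi(r/2)\le C\Phi(r)$.
\end{lem}
\begin{proof}
Let $r=1$. For $n=2$ the first estimate is Caccioppoli's inequality. For $n\ge3$, let $\Gamma_s\in H^1_0(B_2)$ solve $-L\Gamma_s=|B_s|^{-1}\chi_{B_s}$, and let $q$ solve $Lq=0$ in $B_2$ with boundary values $u_i^2$. By \eqref{eq:square},
\[
2\int\Gamma_sA\nabla u_i\cdot\nabla u_i\le\fint_{B_s}(q-u_i^2)+2F\int\Gamma_su_i\le C\sup_{B_2}u_i^2+CF^2 .
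\]
As $s\to0$, $\Gamma_s$ tends to the Green function, which is at least $c|x|^{2-n}$ in $B_1$ \cite{LSW}. Fatou's lemma and \eqref{eq:sup} give the first estimate, and hence the second.

For the third, we may assume that $m=|\{u_2>0\}\cap B_1|/|B_1|\in(0,\frac12]$. Poincar\'e's inequality and \eqref{eq:sup} give
\[
\int_{B_1}u_1^2\le\frac Cm\int_{B_1}|\nabla u_1|^2,\qquad \int_{B_{1/2}}u_2^2\le Cm\int_{B_1}u_2^2\le Cm\int_{B_1}|\nabla u_2|^2 .
\]
It remains to multiply these inequalities.
\end{proof}

\subsection{Correctors}
By \eqref{eq:corr}, the functions $\psi_i=x_i+\phi_i$ solve $L\psi_i=0$. In particular $\phi$ is continuous, and we normalize $\phi(0)=0$. For $p\in\R^n$ put $\psi_p=p\cdot\psi$.

To work at scale $r$, we replace $A,\phi,\sigma$ by $A(rx)$, $\phi(rx)/r$, $\sigma(rx)/r$, and subtract a constant from $\sigma$. If $\eps=\omega(r)<1$, then after this rescaling
\begin{equation}\label{eq:small}
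|\phi|+|\sigma|\le C\eps\ \text{ in }B_3,\qquad\|\psi\|_{H^1(B_2)}\le C,
\end{equation}
the second bound by Caccioppoli's inequality.

\begin{lem}\label{lem:divcurl}
Assume \eqref{eq:small}. If $\eta$ is Lipschitz and vanishes outside $B_1$, and $f\in H^1(B_1)$, then
\begin{align}
\Big|\int\eta\,(A\nabla\psi_i-e_i)\cdot\nabla f\Big|&\le C\eps\|\nabla\eta\|_{L^\infty}\|\nabla f\|_{L^1(B_1)},\label{eq:dc1}\\
\Big|\int\eta\,(A\nabla\psi_i\cdot\nabla\psi_j-\delta_{ij})\Big|&\le C\eps\|\nabla\eta\|_{L^\infty}.\label{eq:dc2}
\end{align}
\end{lem}
\begin{proof}
By skew-symmetry, the first integral equals $-\int\sigma_{ijk}\,\p_k\eta\,\p_jf$. This is clear for smooth $f$ and follows in general by density. For \eqref{eq:dc2}, take $f=\psi_j$ and use $\int\eta\,\p_i\phi_j=-\int\phi_j\,\p_i\eta$.
\end{proof}

\subsection{The constant coefficient inequality}
The operator
\[
-\rho^{-1}\dv(\kappa\nabla f)=x\cdot\nabla f-\tfrac14(1-|x|^2)\Delta f
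\]
is symmetric in $L^2(\rho)$ and preserves the polynomials of degree at most $k$. Let $Y$ be a homogeneous harmonic polynomial of degree $l$, and $k=2j+l$. Up to terms of lower degree, the operator multiplies $|x|^{2j}Y$ by $k+\frac j2(2j+2l+n-2)\ge k$. Hence $L^2(\rho)$ has an orthonormal basis of polynomial eigenfunctions $q$ with eigenvalues $\lambda_q\ge\deg q$. For $f\in H^1(B_1)$ we have $\E(f,q)=\lambda_q\langle f,q\rangle$, and so
\begin{equation}\label{eq:bessel}
\E(f)\ge\sum_q(\deg q)\,\langle f,q\rangle^2 .
\end{equation}
Let $\Pi_0,\Pi_1,\Pi_2$ be the projections onto the eigenfunctions of degree $0,1,2$, and let $\Pi_3$ be the projection onto all the others. The range of $\Pi_1$ consists of the functions $p\cdot x$. Put
\[
X(f)^2=\|\Pi_2f\|^2+2\|\Pi_3f\|^2 .
\]
By \eqref{eq:bessel}, $\E(f)-\|f\|^2\ge X(f)^2-\|\Pi_0f\|^2$. The next result therefore plays the role of the Friedland--Hayman inequality \cite{FH}. Quadratic stability for the classical formula was proved, by different means, in \cite{AKN}.

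\begin{prop}\label{prop:FH}
There is $\mu=\mu(n)\in(0,1)$ such that every $w\in L^2(\rho)$ with $\|w_+\|=\|w_-\|$ satisfies
\[
\|\Pi_0w\|^2\le(1-\mu)X(w)^2 .
\]
\end{prop}
\begin{proof}
Normalize $\|w\|=1$. We first show that
\begin{equation}\label{eq:FH0}
\|\Pi_0w\|^2\le\|\Pi_2w\|^2+\|\Pi_3w\|^2 .
\end{equation}
Let $\ell=2\Pi_0w+\Pi_1w$. The function $(s+\Pi_1w(x))_+^2\rho(x)$ is log-concave in $(s,x)$. By Pr\'ekopa's theorem \cite{P}, its integral in $x$ is log-concave in $s$. Comparing the values at $s=\pm2\Pi_0w$ and $s=0$, and using that $\rho$ is even, we find $2\|\ell_+\|\|\ell_-\|\le\|\Pi_1w\|^2$. Hence $Z=2\|\Pi_0w\|^2+\|\Pi_1w\|^2=\langle w,\ell\rangle$ satisfies
\[
Z\le\langle w_+,\ell_+\rangle+\langle w_-,\ell_-\rangle\le\frac{\|\ell_+\|+\|\ell_-\|}{\sqrt2}\le\Big(\frac{\|\ell\|^2+\|\Pi_1w\|^2}2\Big)^{1/2}=\sqrt Z .
\]
So $Z\le1$, which is \eqref{eq:FH0}.

Suppose that equality holds in \eqref{eq:FH0} and that $w$ is a polynomial. Then $\ell\neq0$, and equality in the Cauchy--Schwarz inequality shows that $w$ is a multiple of $\ell$ on an open set. Thus $w$ is affine, and equality in \eqref{eq:FH0} forces $w=\Pi_1w$.

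Now suppose that the proposition fails along a sequence $w^k$ of unit norm, with $\mu=1/k$. By \eqref{eq:FH0}, $\Pi_3w^k\to0$. A subsequence therefore converges in $L^2(\rho)$ to a polynomial for which \eqref{eq:FH0} is an equality, that is, to a linear function. Write $w^k=\ell^k+m_k+g^k$, with $\ell^k=\Pi_1w^k$ and $m_k=\Pi_0w^k$. Then
\[
\|\ell^k\|\to1,\qquad 0\neq m_k\to0,\qquad \|g^k\|\le(1+o(1))|m_k|.
\]
We have $\int w^k|w^k|\rho=0=\int\ell^k|\ell^k|\rho$, and the derivative of $s|s|$ is $2$-Lipschitz. Hence $\langle|\ell^k|,m_k+g^k\rangle=O(m_k^2)$. Since $g^k$ is orthogonal to the constants, this gives
\[
a|m_k|\le\sqrt{1-a^2}\,\|g^k\|+O(m_k^2),\qquad\text{where } a=\frac{\langle|x_1|,1\rangle}{\|x_1\|}.
\]
Therefore $a^2\le\frac12$. On the other hand, under $\rho\,dx$ the variable $x_1$ has the law of a coordinate of a uniform point on $\mathbb S^{n+3}$. Multiplying it by the length of an independent standard Gaussian vector in $\R^{n+4}$ produces a standard normal variable. Taking first moments, $\sqrt{2/\pi}\le\sqrt{n+4}\,\langle|x_1|,1\rangle=a$. This is a contradiction.
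\end{proof}

\section{Almost monotonicity of the ACF in heterogeneous media}\label{sec:acf}
In this section $\omega_0$ is a small universal constant. Assume \eqref{eq:small} with $\eps\le\omega_0$. Since $\Pi_1\psi_p=p\cdot x+O(\eps|p|)$, every $w$ with $\|w_+\|=\|w_-\|=1$ can be written uniquely as
\begin{equation}\label{eq:decomp}
w=\psi_p+h,\qquad\Pi_1h=0,
\end{equation}
and $|p|\le C$. We measure the distance from $w$ to a corrected linear function by
\[
d^2=\|h\|^2+\E(h).
\]
We begin by transferring Proposition \ref{prop:FH} to the energy $\E_A$.

\begin{lem}\label{lem:replace}
If in addition $w\in H^1(B_1)$, then
\[
\E_A(h)-\|h\|^2\ge cd^2-C\eps^2-C\eps\|h\|^2_{H^1(B_1)} .
\]
\end{lem}
\begin{proof}
Let $\theta=\mu/16$ and fix an integer $N\ge3\Lambda/\theta$. We replace $h$ by its projection $g$ onto the polynomials of degree at most $N$, and put $\Xi=\p_ig\,\nabla\psi_i$. Note that $\E(g,h)=\E(g)$ and $\|g\|_{C^2(B_1)}\le C\|h\|$. Apply \eqref{eq:dc1} with $\eta=\kappa\p_ig$ and \eqref{eq:dc2} with $\eta=\kappa\p_ig\,\p_jg$. This gives
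\[
\E_A(h)\ge2\int\kappa A\Xi\cdot\nabla h-\int\kappa A\Xi\cdot\Xi\ge\E(g)-C\eps\|h\|^2_{H^1(B_1)} .
\]
Also $\E_A(h)\ge\Lambda^{-1}\E(h)$, and $\theta\Lambda^{-1}\E(h)\ge3\|h-g\|^2$ by \eqref{eq:bessel}. Combining the two lower bounds for $\E_A(h)$ with weights $1-2\theta$ and $2\theta$, we obtain
\[
\E_A(h)\ge(1-2\theta)\big(2\|\Pi_2h\|^2+3\|\Pi_3h\|^2\big)+\theta\Lambda^{-1}\E(h)-C\eps\|h\|^2_{H^1(B_1)} .
\]
Since $\Pi_1h=0$, it follows that
\[
\E_A(h)-\|h\|^2\ge(1-4\theta)X(h)^2-\|\Pi_0h\|^2+\theta\Lambda^{-1}\E(h)-C\eps\|h\|^2_{H^1(B_1)} .
\]
Now $w-h=p\cdot x+O(\eps)$, so Proposition \ref{prop:FH} gives $\|\Pi_0h\|^2\le(1-\frac\mu2)X(h)^2+C\eps^2$. In particular $\|h\|^2\le2X(h)^2+C\eps^2$, and the lemma follows.
\end{proof}

Consider now an $F$-admissible pair in a neighborhood of $\overline B_R$, and radii $r=e^t\le R$ with $\Psi(r)>0$ and $\omega(r)\le\omega_0$. Set
\[
P(t)=\log\Psi(r),\qquad w_t(x)=\frac{u_1(rx)}{\sqrt{H_1(r)}}-\frac{u_2(rx)}{\sqrt{H_2(r)}},\qquad b(t)=\sum_{i=1}^2\frac{Fr^2}{\sqrt{H_i(r)}} .
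\]
The functions $(w_t)_\pm$ have unit norm and form a $b(t)$-admissible pair for the rescaled operator. Let $\psi^t(x)=\psi(rx)/r$. We denote by $p(t)$, $h_t$, $d(t)$ the quantities associated with $w_t$ by \eqref{eq:decomp}, and put
\[
M(t)=\int(\psi^t\otimes\psi^t-x\otimes x)\rho,\qquad \mathcal S(f)=\int f^2(\Delta\kappa-2\rho).
\]
Since $r\p_r\big(r^{-n}\rho(x/r)\big)=r^{-n}(\Delta\kappa)(x/r)$, we have
\begin{equation}\label{eq:deriv}
P'(t)=\mathcal S(w_t),\qquad p\cdot M'(t)p=\mathcal S(\psi^t_p)\quad\text{for all }p\in\R^n.
\end{equation}
As $\mathcal S(p\cdot x)=0$, we also have $|M(t)|+|M'(t)|\le C\omega(r)$.

\begin{lem}\label{lem:diff}
Let $\tau\in(0,1]$ and $(1+\tau)r\le R$. With $\eps=\omega(r)$ and $D=\|h_t\|_{H^1(B_{1+\tau})}$,
\[
P'(t)\ge p(t)\cdot M'(t)p(t)+cd(t)^2-C\eps^2-C\Big(\frac\eps\tau D+b(t)\Big)(1+D).
\]
\end{lem}
\begin{proof}
We work at scale $r$ and drop $t$ from the notation. Let $z=w^2-\psi_p^2=2\psi_ph+h^2$, so that $\|\nabla z\|_{L^1(B_{1+\tau})}\le CD(1+D)$. Take a cut-off $\zeta\ge0$ supported in $B_{1+\tau}$, with $\zeta=1$ on $B_1$ and $|\nabla\zeta|\le2/\tau$. For a suitable universal $C_0$, the test function
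\[
\eta=\kappa+\phi_i\p_i\kappa+C_0\eps\zeta
\]
satisfies $\kappa\le\eta\le\kappa+C\eps$ and $\nabla\eta=\p_i\kappa\,\nabla\psi_i+O(\eps/\tau)$. By \eqref{eq:dc1},
\[
\int z\Delta\kappa=-\int\nabla z\cdot\nabla\kappa\ge-\int A\nabla z\cdot\nabla\eta-C\frac\eps\tau D(1+D).
\]
Apply \eqref{eq:square} to $w_+$ and $w_-$, and subtract the corresponding identity for the solution $\psi_p$. We get
\[
-\int A\nabla z\cdot\nabla\eta\ge2\E_A(h)+4\int\eta A\nabla\psi_p\cdot\nabla h-Cb(1+D).
\]
The term linear in $h$ is small. Indeed, by \eqref{eq:dc1} and $\Pi_1h=0$,
\[
\int\eta A\nabla\psi_p\cdot\nabla h=\int\kappa\,p\cdot\nabla h+O(\eps D)=\langle p\cdot x,h\rangle+O(\eps D)=O(\eps D).
\]
Similarly $\int z\rho=\|h\|^2+O(\eps D)$. Therefore
\[
\mathcal S(w)-\mathcal S(\psi_p)\ge2\big(\E_A(h)-\|h\|^2\big)-C\Big(\frac\eps\tau D+b\Big)(1+D).
\]
We conclude by Lemma \ref{lem:replace} and \eqref{eq:deriv}.
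\end{proof}

The error $D$ will be controlled by the gain $d$ at a larger scale. Put $\delta(t)=\min\{1,d(t)\}$.

\begin{lem}\label{lem:scales}
Let $1\le s-t\le3$, $e^s\le R$, $b(s)\le1$ and $\eps=\omega(e^t)$. Suppose that $H_i(e^s)\le e^{6n+13}H_i(e^t)$ for $i=1,2$, and let $\beta_i(t,s)=e^{t-s}\big(H_i(e^s)/H_i(e^t)\big)^{1/2}$. Then
\[
\|h_t\|_{H^1(B_2)}+|p(t)-p(s)|+|\beta_1-1|+|\beta_2-1|\le C\big(\eps+\delta(s)\big).
\]
\end{lem}
\begin{proof}
Let $\lambda=e^{s-t}$ and $v(x)=\lambda w_s(x/\lambda)$. Then $w_t=\beta_1v_+-\beta_2v_-$ and $\beta_i\le C$. Since $2/\lambda<3/4$, Caccioppoli's inequality gives $\|v\|_{H^1(B_2)}\le C$, and the definition of $d(s)$ gives
\[
\|v-\psi^t_{p(s)}\|_{H^1(B_2)}\le Cd(s).
\]
The left-hand side of the claim is thus bounded, so we may assume that $d(s)=\delta(s)$.

Both $\|(w_s)_+\|=1$ and $\|v_+\|=1/\beta_1$ differ from $\|(p(s)\cdot x)_+\|$ by at most $C(\eps+\delta(s))$. The same holds for the negative parts. This proves the bound on $|\beta_i-1|$, and consequently
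\[
\|w_t-\psi^t_{p(s)}\|_{H^1(B_2)}\le C\big(\eps+\delta(s)\big).
\]
Applying $\Pi_1$ gives the bound on $|p(t)-p(s)|$, and then the bound on $h_t$ follows.
\end{proof}

\begin{prop}\label{prop:sum}
There is a universal $b_*>0$ with the following property. If $\Psi(r)>0$, $\omega(r)\le\omega_0$ and $\bar b:=\sup_{[\log r,\log R]}b\le b_*$, then there is $R'\in[r,R]$ with $R'>e^{-3}R$ and
\[
\log\Psi(r)\le\log\Psi(R')+C\big(\omega(r)+\bar b+\mathcal D(r,R)\big).
\]
\end{prop}
\begin{proof}
Let $t_j=\log r+j$, and set
\[
\eps_j=\omega(e^{t_j}),\quad b_j=b(t_j),\quad \delta_j^2=\int_{t_j}^{t_{j+1}}\delta(t)^2\,dt,\quad Q_j=P(t_j)-p(t_j)\cdot M(t_j)p(t_j).
\]
For each $j$ with $t_{j+3}\le\log R$ there are two possibilities.

\medskip\noindent\underline{\bf Case 1: $P(t_{j+3})-P(t_j)\le1$.}
Choose $s\in[t_{j+2},t_{j+3}]$ with $\delta(s)\le\delta_{j+2}$, and let $\gamma_j=\eps_j+\delta_{j+2}$. Since each $r^nH_i(r)$ is non-decreasing, Lemma \ref{lem:scales} applies to $s$ and every $t\in[t_j,t_{j+1}]$, and $b(t)\le Cb_j$ on this interval. Lemma \ref{lem:diff} with $\tau=1$ then gives
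\[
P'(t)\ge p(s)\cdot M'(t)p(s)+c\delta(t)^2-C\eps_j\gamma_j-Cb_j .
\]
Integrate over $[t_j,t_{j+1}]$, and replace $p(s)$ by $p(t_j)$ and $p(t_{j+1})$ in the two boundary terms. This costs $C\eps_j\gamma_j$, so
\[
Q_{j+1}-Q_j\ge c\delta_j^2-C\eps_j\gamma_j-C_1b_j .
\]
Next, $b_j\le e^{-1}\max_i\big(\beta_i(t_j,s)/\beta_i(t_{j+1},s)\big)\,b_{j+1}$. By Lemma \ref{lem:scales}, either $b_j\le\frac12b_{j+1}$ or $\delta_{j+2}\ge c$. In both cases $b_j\le b_{j+1}-b_j+C\bar b\,\delta_{j+2}^2$. Hence $\hat Q_j=Q_j+C_1b_j$ satisfies
\[
\hat Q_{j+1}-\hat Q_j\ge c\delta_j^2-C\eps_j^2-C\eps_j\delta_{j+2}-C\bar b\,\delta_{j+2}^2 .
\]

\medskip\noindent\underline{\bf Case 2: $P(t_{j+3})-P(t_j)>1$.}
If $\omega_0$ and $b_*$ are small, then
\[
\hat Q_{j+3}-\hat Q_j\ge\tfrac12\ge\tfrac16\big(\delta_j^2+\delta_{j+1}^2+\delta_{j+2}^2\big).
\]

\medskip
Starting from $j=0$, we advance by one step in Case 1 and by three in Case 2, until we reach an index $k$ with $\log R-3<t_k\le\log R$. Now add the inequalities. The error terms containing $\delta_k$ or $\delta_{k+1}$ are at most $C(\eps_0+\bar b)$. For $b_*$ small, Young's inequality absorbs the other $\delta_{j+2}$ into the gain $c\sum_{j<k}\delta_j^2$. Thus
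\[
\hat Q_k-\hat Q_0\ge-C\sum_{j<k}\eps_j^2-C(\eps_0+\bar b).
\]
Finally, $\sum_{j<k}\eps_j^2\le\eps_0^2+\mathcal D(r,R)$ and $|\hat Q_j-P(t_j)|\le C(\eps_0+\bar b)$. We take $R'=e^{t_k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acf}]
Decreasing $R$ slightly and passing to the limit, we may assume that the pair is defined near $\overline B_R$. In estimating $\Psi(r)$ we may assume that $\Psi(r)>0$. On the initial range of radii where $\omega>\omega_0$, \eqref{eq:trivial} gives $P'\ge-2n-4\ge-C\omega^2$. So we may also assume that $\eps:=\omega(r)\le\omega_0$.

To prove \eqref{eq:Psi}, it remains by Proposition \ref{prop:sum} to pass from $R'$ to $R$. There is nothing to do if $\Psi(R')\le\Psi(R)$. Otherwise, the monotonicity of $r^nH_i(r)$ gives $H_i(R)\le CH_i(e^t)$ for $\log R'\le t\le\log R$. Let $\tau\in(0,1)$. For $\log R'\le t\le\log R-3\tau$ we deduce that $\int_{B_{1+2\tau}}w_t^2\le C/\tau$. By Caccioppoli's inequality, $D^2\le C\tau^{-3}$ in Lemma \ref{lem:diff}, so that $P'(t)\ge-C\eps\tau^{-4}$. On the remaining interval we use \eqref{eq:trivial}. Altogether,
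\[
\log\Psi(R')\le\log\Psi(R)+C(\eps\tau^{-4}+\tau).
\]
We take $\tau=\eps^{1/5}$, or let $\tau\to0$ if $\eps=0$.

For $r\le R/8$, \eqref{eq:Phi} follows from Lemma \ref{lem:compare} and \eqref{eq:Psi}, applied to the radii $4r$ and $R/2$. For $r>R/8$ it is trivial.

To prove \eqref{eq:CJK}, rescale to $R=1$ and let $K^2=F^2+\int_{B_1}(u_1^2+u_2^2)$. At radii up to $\frac12$ we have $H_i\le CK^2$, and hence
\[
b=F\big(\sqrt{H_1}+\sqrt{H_2}\big)\Psi^{-1/2}\le CK^2\Psi^{-1/2}.
\]
So $b\le b_*$ wherever $\Psi\ge C_2K^4$, for a large universal $C_2$. Suppose that $r<\frac12$ and $\Psi(r)>C_2K^4$. Let $R_1\le\frac12$ be maximal such that $\Psi\ge C_2K^4$ on $[r,R_1]$. Then $\Psi(R_1)\le CK^4$. By Proposition \ref{prop:sum} on $[r,R_1]$ and \eqref{eq:trivial}, we obtain
\[
\Psi(r)\le Ce^{C\mathcal D(r,1)}K^4 .
\]
This bound therefore holds for all $r\le\frac12$. For $r\le\frac18$, Lemma \ref{lem:compare} gives $\Phi(r)\le C\Psi(4r)+CK^4$, which finishes the proof.
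\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}
For $A=\diag(1,a(x_1))$ the coordinate functions are solutions. Thus \eqref{eq:corr} holds with $\phi=0$ and with the non-zero entries of $\sigma$ equal to $\pm\int_0^{x_1}(a-1)$. Part (a) exploits the loss in the ACF exponent when the two phases see different matrices, a phenomenon studied in \cite{ST}.

\begin{proof}[Proof of Theorem \ref{thm:sharp} \textup{(a)}]
Let $a=1+\eps\operatorname{sgn}x_1$, so that $\omega\le C\eps$. In the variables $y=(\sqrt a\,x_1,x_2)$, solutions are harmonic off $\{y_1=0\}$ and satisfy $k\,\p_1u(0^+,y_2)=\p_1u(0^-,y_2)$, where $k=\sqrt{(1+\eps)/(1-\eps)}\ge1+\eps$. Let $\theta$ be the polar angle of $y$ and let $\tau>0$ be small. Define
\[
u_1=|y|^{\gamma_1}\begin{cases}\cos\gamma_1\theta,&|\theta|\le\frac\pi2,\\[2pt] B\sin\gamma_1(\frac\pi2+\tau-|\theta|),&\frac\pi2<|\theta|<\frac\pi2+\tau,\end{cases}
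\]
with $B$ chosen to make $u_1$ continuous. On the complementary sector let $u_2=|y|^{\gamma_2}\cos\gamma_2(\theta-\pi)$, where $\gamma_2=\pi/(\pi-2\tau)$. Extend both functions by zero.

The transmission condition reads $\cot(\gamma_1\pi/2)=k\tan(\gamma_1\tau)$, which has a solution $\gamma_1=1-\frac2\pi k\tau+O(\tau^2)$. The pair is then admissible, and
\[
\gamma_1+\gamma_2\le2-\tfrac2\pi\eps\tau+C\tau^2\le2-c\eps^2
\]
when $\tau$ is a small multiple of $\eps$. Both $\Phi$ and $\Psi$ are homogeneous of degree $2(\gamma_1+\gamma_2)-4$.
\end{proof}

For part (b) we use that an interface can turn at almost no cost if it turns slowly, as in the spiral of \cite{AK}. Fix a smooth function $\Theta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Given $\beta>0$ and $\theta^\pm\in\{0,\frac\pi2\}$, let $\nu^\pm=(\cos\theta^\pm,\sin\theta^\pm)$, $K=e^{2/\beta}$, and
\[
\vartheta(t)=\theta^-+(\theta^+-\theta^-)\Theta(\beta t),\qquad V=\big\{e^t(\cos\theta,\sin\theta):|\theta-\vartheta(t)|<\tfrac\pi2\big\}.
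\]
The set $V$ is disjoint from $-V$. It coincides with $\{y\cdot\nu^->0\}$ in $B_1$ and with $\{y\cdot\nu^+>0\}$ outside $B_{\sqrt K}$.

\begin{lem}\label{lem:turn}
For each small $\beta$ there is $\delta(\beta)>0$ with the following property. Suppose that $\frac13\le\tilde a\le3$ and $|\int_0^{y_1}(\tilde a-1)|\le\delta(\beta)$ for $|y_1|\le K$. Let $u\ge0$ be continuous on the closure of $U=V\cap\{\beta<|y|<K\}$ and solve $\dv(\diag(1,\tilde a(y_1))\nabla u)=0$ in $U$. If $u\ge y\cdot\nu^+$ on $V\cap\p B_K$, then $u\ge y\cdot\nu^--C\beta$ on $V\cap\p B_1$.
\end{lem}
\begin{proof}
Put $\xi=\theta-\vartheta(t)$, $q=\vartheta'(t)$, $m=1+\beta^2$ and $\gamma=1+C_0\beta^2$. Consider $v=e^g$, where
\[
g=\gamma t+q\xi+m\log\cos\xi .
\]
Then $g_\theta=q-m\tan\xi$ and $g_t=\gamma+q'\xi-qg_\theta$, with $q=O(\beta)$ and $q',q''=O(\beta^2)$. If $C_0\beta\le1$, we compute
\[
g_{tt}+g_{\theta\theta}+g_t^2+g_\theta^2=\gamma^2-1+(1+q^2)m(m-1)\tan^2\xi+O(\beta^2)(1+|\tan\xi|),
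\]
with an implied constant independent of $C_0$. This is non-negative for $C_0$ large, so $v$ is subharmonic in $V$. Moreover, $v=0$ on $\p V$, and on the three circles we have
\[
v\le\beta\ \text{ on }\p B_\beta,\qquad v\ge y\cdot\nu^--\beta^2\ \text{ on }\p B_1,\qquad v\le e^{2C_0\beta}y\cdot\nu^+\ \text{ on }\p B_K .
\]
Let $\bar u$ be harmonic in $U$, equal to $y\cdot\nu^+$ on the outer arc and to $0$ on the rest of $\p U$. By comparison with $e^{-2C_0\beta}(v-\beta)$, we have $\bar u\ge y\cdot\nu^--C\beta$ on $V\cap\p B_1$.

The solution $\tilde u$ with coefficient $\tilde a$ and the same data lies below $u$. It therefore suffices to show that $\tilde u\to\bar u$ uniformly as $\delta\to0$. Since $U$ is Lipschitz, these solutions are bounded in $H^1(U)$ and in a H\"older space on $\overline U$. They satisfy $\int\tilde u(\p_{11}\varphi+\tilde a\,\p_{22}\varphi)=0$ for test functions $\varphi$, and $\tilde a\to1$ weakly-$*$. So every limit is harmonic and equals $\bar u$.
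\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp} \textup{(b)}]
\emph{Step 1: the medium.}
Let $s$ be the $1$-periodic function equal to $1$ on $[0,\frac12)$ and to $-1$ on $[\frac12,1)$. Let $\zeta_j$ be independent and uniform on $\R/\mathbb Z$. For periods $P_j$ with rationally independent reciprocals, set
\[
S_k(x_1)=\sum_{j\le k}\frac{s(\zeta_j+x_1/P_j)}j,\qquad a=1+\frac12\sin\Big(\lim_{k\to\infty}S_k\Big),\qquad c_k=\prod_{j\le k}\cos\frac1j .
\]
The series converges almost surely at each point, since its signs are independent. The linear flow on the infinite torus with frequencies $1/P_j$ is ergodic, so $a$ is stationary and ergodic. Its mean is $1$, and the ergodic theorem gives $\omega(r)\to0$.

Let $\beta_k=2^{-k}\beta_*$, with $\beta_*$ small, and let $K_k=e^{2/\beta_k}$. We choose the periods and scales $\ell_k$ inductively. Given $P_1,\dots,P_k$, Weyl's equidistribution theorem provides $\ell_k\ge10K_{k-1}\ell_{k-1}/\beta_k$ such that, for all phases $\zeta_j$,
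\begin{equation}\label{eq:weyl}
\Big|\frac1{\ell_k}\int_0^{\ell_ky_1}\big(e^{iS_k}-c_k\big)\Big|\le\delta(\beta_k)\qquad\text{for }|y_1|\le K_k .
\end{equation}
We then take $P_{k+1}\ge4^kK_k\ell_k$. By the Borel--Cantelli lemma, almost surely there is $k_0$ such that, for $k\ge k_0$, all terms with $j>k$ are constant on $\{|x_1|\le K_k\ell_k\}$. On that set
\[
a=1+\tfrac12\sin(S_k+T_k),\qquad T_k=\sum_{j>k}\frac{s(\zeta_j)}j .
\]
Put $\bar a_k=1+\frac12c_k\sin T_k$. By \eqref{eq:weyl}, Lemma \ref{lem:turn} applies with $\beta=\beta_k$ and $\tilde a=a/\bar a_k$ in the coordinates
\[
y=\ell_k^{-1}\big(x_1,x_2/\sqrt{\bar a_k}\big).
\]
We write $E_k(\varrho)$ for the ellipse $\{|y|<\varrho\}$. The addition formula gives
\[
\bar a_{k-1}-\bar a_k=\tfrac12c_{k-1}\,s(\zeta_k)\sin\tfrac1k\,\cos T_k .
\]
Here $\inf c_k>0$ and, almost surely, $T_k\to0$ and $\sum_k(1+s(\zeta_k))/k=\infty$. Hence
\begin{equation}\label{eq:diverge}
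\prod_k\max\{1,\bar a_{k-1}/\bar a_k\}=\infty .
\end{equation}

\emph{Step 2: the pair.}
Let $i_k=2$ if $\bar a_{k-1}>\bar a_k$, and $i_k=1$ otherwise. Define $\Omega$ to coincide, in $E_k(K_k)\setminus E_{k-1}(K_{k-1})$, with the set $V$ in the $k$-th coordinates, where $\nu^-=e_{i_k}$ and $\nu^+=e_{i_{k+1}}$. For $k=k_0$ we use this definition in all of $E_{k_0}(K_{k_0})$.

Fix $N>k_0$. Let $u_1$ solve $Lu_1=0$ in $\Omega\cap E_N(K_N)$, with data $x_{i_{N+1}}$ on the outer arc and $0$ elsewhere. Define $u_2$ in the same way in $-\Omega$, with data $-x_{i_{N+1}}$. Extended by zero, these functions form an admissible pair, and
\begin{equation}\label{eq:outer}
\Psi(K_N\ell_N/2)\le C .
\end{equation}

\emph{Step 3: propagating a lower bound inwards.}
Put $\lambda_k(1)=1$, $\lambda_k(2)=\sqrt{\bar a_k}$ and $\mu_k=\lambda_k(i_{k+1})/\lambda_k(i_k)$. Suppose that a multiple $u$ of $u_1$ satisfies $u\ge x_{i_{k+1}}$ on $\Omega\cap\p E_k(K_k)$. Writing $i=i_k$, Lemma \ref{lem:turn} gives
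\begin{equation}\label{eq:in1}
u\ge\mu_k(x_i-C\beta_k\ell_k)\quad\text{on }\Omega\cap\p E_k(1).
\end{equation}
We claim that, if $k>k_0$,
\begin{equation}\label{eq:in2}
u\ge\mu_k(1-C\beta_{k-1})x_i\quad\text{on }\Omega\cap\p E_{k-1}(K_{k-1}).
\end{equation}
We use the boundary Harnack principle \cite{CFMS} with the solution $x_i$. It implies that a non-negative subsolution $f$ in a half disc $B_\varrho^+\subset\{x_i>0\}$, vanishing on the flat side $\{x_i=0\}$, satisfies $f\le C\varrho^{-1}x_i\sup f$ in $B^+_{\varrho/2}$.

In $E_k(1)\setminus E_{k-1}(\sqrt{K_{k-1}})$ the set $\Omega$ is the half plane $\{x_i>0\}$, and $f=(x_i-u/\mu_k)_+$ is a subsolution there. Let $\varrho_0=2\sqrt{K_{k-1}}\,\ell_{k-1}$. Then $(f-\varrho_0)_+$ vanishes near the inner arc, and so extends by zero to a subsolution in the half ellipse $E_k(1)\cap\{x_i>0\}$. It is at most $C\beta_k\ell_k$ by \eqref{eq:in1}. Hence $f\le\varrho_0+C\beta_kx_i$ in $B_{\ell_k/4}$.

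Now apply the same estimate to $(f-C\beta_kx_i)_+\le\varrho_0$, in half discs of radius $K_{k-1}\ell_{k-1}/4$ centered at the endpoints of the arc in \eqref{eq:in2}. On the rest of that arc, $x_i\ge cK_{k-1}\ell_{k-1}$. We find $f\le C(\beta_k+K_{k-1}^{-1/2})x_i$ on the whole arc, which proves \eqref{eq:in2}.

\emph{Step 4: conclusion.}
Iterate \eqref{eq:in2} from $k=N$ to $k=k_0+1$, and then use \eqref{eq:in1} and the maximum principle. We obtain $u_1\ge m_N(x_{i_{k_0}}-C\beta_{k_0}\ell_{k_0})$ in $E_{k_0}(1)$, where
\[
m_N\ge c\prod_{k=k_0}^N\mu_k\ge c\prod_{k=k_0+1}^N\frac{\lambda_{k-1}(i_k)}{\lambda_k(i_k)}=c\prod_{k=k_0+1}^N\max\{1,\bar a_{k-1}/\bar a_k\}^{1/2}.
\]
By \eqref{eq:diverge}, $m_N\to\infty$. The reflected bound holds for $u_2$, so $\Psi(\ell_{k_0}/2)\ge cm_N^4$. By Lemma \ref{lem:compare} and \eqref{eq:outer}, for every fixed $r\ge\ell_{k_0}$ and all large $N$,
\[
\Phi(r)\ge c(\ell_{k_0}/r)^4m_N^4,\qquad\Phi(K_N\ell_N/8)\le C .
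\]
Letting $N\to\infty$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:lip}}\label{sec:lip}
Constants now have the dependence stated in the theorem. We follow the classical scheme of \cite{ACF,C}, and use three known facts about H\"older coefficients.
\begin{enumerate}
\item If $A$ is also periodic, a solution in any ball $B_\ell$ satisfies $|\nabla u(0)|\le C\ell^{-1}\sup_{B_\ell}|u|$ \cite{AL}.
\item A continuous admissible pair in $B_1$ vanishing at the origin satisfies $\Phi(s)\le C\|u_1\|^2_{L^2(B_{1/2})}\|u_2\|^2_{L^2(B_{1/2})}$ for all small $s$ \cite{C,MP}.
\item Hopf's lemma holds in balls of bounded radius \cite{FG}.
\end{enumerate}
We first remove the restriction on the radius in (3).

\begin{lem}\label{lem:hopf}
Let $u>0$ solve $Lu=0$ in $B_\ell(x_0)$, and let $y\in\p B_\ell(x_0)$ have inner normal $\nu$. Then $\liminf_{s\downarrow0}u(y+s\nu)/s\ge cu(x_0)/\ell$.
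\end{lem}
\begin{proof}
By (3) we may assume that $\ell$ is large. In $B_\ell(x_0)\setminus B_{\ell/2}(x_0)$, let $v$ and $v_A$ solve $\Delta v=0$ and $Lv_A=0$, with data $1$ on the inner sphere and $0$ on the outer one. By \eqref{eq:corr},
\[
L(v+\phi_i\p_iv)=\dv\big((\phi_iA-\sigma_i)\nabla\p_iv\big).
\]
The correctors are bounded (see the appendix), so the field on the right is $O(\ell^{-2})$. The maximum principle \cite[Theorem 8.16]{GT} gives $|v_A-v|\le C/\ell$. Hence $v_A(y+\ell_1\nu)\ge1/\ell$ for a large constant $\ell_1$ and all $\ell>2\ell_1$. By Harnack's inequality, $u\ge cu(x_0)v_A$. It remains to apply (3) in $B_{\ell_1}(y+\ell_1\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Since $\nabla u=0$ almost everywhere on $\{u=0\}$, it suffices by symmetry to consider $x_0\in B_{R/2}$ with $u(x_0)>0$. Let $\ell$ be the distance from $x_0$ to $\{u=0\}$. If $\ell\ge R/4$, then $|\nabla u(x_0)|\le CK$ by (1).

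Otherwise, let $y$ be a nearest zero. The pair $(u_+,u_-)$ is admissible in $B_{R/4}(y)$, and we center the functionals at $y$. Corollary \ref{cor:media} gives $\Psi(1)\le C\Psi(R/4)\le CK^4$. By (2), Lemma \ref{lem:compare} and \eqref{eq:sup},
\[
\sup_{B_s(y)}u_+\ \sup_{B_s(y)}u_-\le CK^2s^2\qquad\text{for all small }s.
\]
Let $\alpha=\liminf_{s\downarrow0}u(y+s\nu)/s$. If $\alpha>1$, then $\limsup_{s\downarrow0}s^{-1}\sup_{B_s(y)}u_-\le CK^2$, and \eqref{eq:fb} gives $\alpha\le G(CK^2)$. Finally, by (1), Harnack's inequality and Lemma \ref{lem:hopf},
\[
|\nabla u(x_0)|\le Cu(x_0)/\ell\le C\alpha\le C\big(1+G(CK^2)\big).\qedhere
\]
\end{proof}

\appendix
\section{Correctors in periodic and random media}
In periodic and in stationary ergodic media, \eqref{eq:corr} has a solution $(\phi,\sigma)\in H^1_\loc$ satisfying
\begin{equation}\label{eq:gauge}
-\Delta\sigma_{ijk}=\p_j(A\nabla\psi_i)_k-\p_k(A\nabla\psi_i)_j ;
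\end{equation}
see \cite[Lemma 1]{GNO}. In the periodic case it is periodic. Let
\[
\omega_2(r)=\frac1r\Big(\fint_{B_r}\Big|(\phi,\sigma)-\fint_{B_r}(\phi,\sigma)\Big|^2\Big)^{1/2}.
\]
The assumption in Corollary \ref{cor:media} (b) is that
\begin{equation}\label{eq:moment}
\mathbb E\big[\omega_2(r)^2\big]\le Cr^{-\gamma}\qquad\text{for some }\gamma>0\text{ and all }r\ge1 .
\end{equation}
Under finite range of dependence, \cite[Corollary 2]{GO} gives the stronger bound $Cr^{-2}\log(2+r)$.

\begin{lem}\label{lem:interp}
There is a universal $\theta>0$ such that, if $\omega_2(r)\le N$, then
\[
\osc_{B_{r/4}}(\phi,\sigma)\le C(n,\Lambda,N)\,r\,\omega_2(r)^\theta .
\]
\end{lem}
\begin{proof}
Rescale to $r=1$ and subtract the averages. By the De Giorgi--Nash theorem and Caccioppoli's inequality, there is $\alpha\in(0,1)$ with $\|\psi\|_{C^\alpha(B_{3/4})}\le C$ and
\[
\int_{B_s(x)}|\nabla\psi|^2\le Cs^{n-2+2\alpha}\qquad\text{for }x\in B_{1/2},\ s\le\tfrac18 .
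\]
Campanato's estimate for \eqref{eq:gauge} then gives $\|\sigma\|_{C^\alpha(B_{1/4})}\le C$. We conclude by interpolating between $C^\alpha$ and $L^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:media}]
In the periodic case, the energy estimate bounds $(\phi,\sigma)$ in $H^1$ of a period cell. Lemma \ref{lem:interp}, at a fixed scale larger than the cell, shows that $(\phi,\sigma)$ is bounded. Thus $\omega(r)\le C/r$.

In the random case, \eqref{eq:moment} and the Borel--Cantelli lemma give $\omega_2(2^k)\le2^{-k\gamma/4}$ for all large $k$, almost surely. By Lemma \ref{lem:interp}, $\omega(r)\le Cr^{-\gamma\theta/4}$ for large $r$. In both cases we conclude by Theorem \ref{thm:acf}.
\end{proof}

\end{document}
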